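\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1.}\ }
\newcommand{\cqfd}{\hfill\rule{2mm}{2mm}\medbreak}
\title{Global exact controllability of the three-dimensional Navier-Stokes system with a single scalar input}
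\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent\textbf{Abstract}

\medskip
We prove that the Navier-Stokes equations with no-slip boundary conditions in a smooth bounded domain of $\R^3$ are globally exactly controllable to the trajectories, in any positive time, by a force $(0,0,h(t)b(x))$. The profile $b\in L^2$ is fixed once and for all and is supported in an arbitrarily small ball. The control is the smooth real-valued function of time $h$. By the M\"untz theorem, the Stokes system is never null controllable by such a force. We construct $b$ by convex integration, in such a way that the convective term turns different frequencies of $h$ into different stresses. A Carleman estimate with finitely many observations then gives the local result. For large data we also use a recent theorem of Liao, L\"u, Wang and Zhang.

\section{Introduction}
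\subsection{Notations and main theorem}
Throughout, $\Omega$ is a bounded connected open subset of $\R^3$ with $C^\infty$ boundary, $\omega$ is a nonempty open subset of $\Omega$, $T>0$ and $Q:=(0,T)\times\Omega$. We write $V$ for the space of divergence-free fields in $H^1_0(\Omega)^3$, $H$ for its closure in $L^2(\Omega)^3$, and $e:=(0,0,1)$.

Given $b\in L^2(\Omega)$, which we call the \emph{profile}, we consider the control system
\begin{equation}\label{NS}
\left\{\begin{aligned}
y_t-\Delta y+(y\cdot\nabla)y+\nabla p&=(0,0,h(t)b(x))&&\text{in }Q,\\
\nabla\cdot y&=0&&\text{in }Q,\\
y&=0&&\text{on }(0,T)\times\partial\Omega,
\end{aligned}\right.
\end{equation}
in which the only control is $h:(0,T)\to\R$. A solution is \emph{strong} if
$$y\in\mathcal E:=L^2((0,T),H^2(\Omega)^3\cap V)\cap H^1((0,T),H)\subset C([0,T],V).$$
One then has $p\in L^2((0,T),H^1(\Omega))$, and $y$ is determined by $y(0)$ and $h$. A \emph{free trajectory} is a strong solution on $[0,T]$ with $h=0$.

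\begin{Theorem}\label{main}
There exists $b\in L^2(\Omega)$, supported in $\omega$, such that the following properties hold for every $T>0$.
\begin{enumerate}
\item[(i)] For every $y^0\in V$ and every free trajectory $\widehat y$, there exist $h\in C^\infty_c(0,T)$ and a strong solution $y$ of \eqref{NS} such that $y(0)=y^0$ and $y(t)=\widehat y(t)$ for $t$ close to $T$.
\item[(ii)] For every free trajectory $\widehat y$, every $m\in\mathbb N$ and every $r>0$, there exists $\eta>0$ such that, if $\|y^0-\widehat y(0)\|_V\leqslant\eta$, one can require in (i) that
$$\|h\|_{C^m([0,T])}+\|y-\widehat y\|_{\mathcal E}\leqslant r.$$
\item[(iii)] For every $y^0\in V$, the states $y(T)$ reached by strong solutions with $y(0)=y^0$ and $h\in C_c^\infty(0,T)$ are dense in $H$.
\end{enumerate}
The profile depends only on the choice of a closed ball in $\omega$. In particular it is the same for all the domains $\Omega$ containing this ball.
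\end{Theorem}

\begin{Remark}
Let $y^0\in H$ and let $\widehat y$ be any uncontrolled Leray-Hopf solution. Then $\widehat y$ and an uncontrolled Leray-Hopf solution issued from $y^0$ are both strong on some interval $[t_1,t_2]\subset(0,T)$. Applying (i) on this interval gives a weak solution of \eqref{NS} which starts from $y^0$ and equals $\widehat y$ on $[t_2,T]$.
\end{Remark}

\begin{Remark}
The numbers of components and of inputs in \eqref{NS} are minimal. On the other hand our profile is rough, and the proof uses this. We do not know whether $b$ can be chosen smooth, or even bounded.
\end{Remark}

\subsection{Earlier results}
Local exact controllability to the trajectories with a control in $L^2((0,T)\times\omega)^3$ is classical, see \cite{FGIP} and its references. Carre\~no and Guerrero \cite{CG} obtained local null controllability with one vanishing component for an arbitrary $\omega$. Coron and Lissy \cite{CL} then stated the local null controllability with a force $(0,0,v)$, where $v\in L^2((0,T)\times\omega)$. Their theorem is the case $\widehat y=0$ of (ii), with $v=hb$.

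The problem with large data was solved very recently. Huang, Liu and Zhuo \cite{HLZ} proved global exact controllability to the trajectories with three components, and global approximate and null controllability with one. Liao, L\"u, Wang and Zhang \cite{LLWZ} proved global exact controllability to the trajectories with a force $(0,0,v)$, where $v\in C_c^\infty((0,T)\times\omega)$. Another proof is given by Huang, Liu, Zhang and Zhuo \cite{HLZZ}. These are the closest results to Theorem~\ref{main}. In all of them, $v(t,\cdot)$ ranges over an infinite-dimensional space.

Forces with finitely many fixed profiles have been studied from the point of view of approximate controllability, following Agrachev and Sarychev \cite{AS} and Shirikyan \cite{Sh}. Agrachev \cite{Ag} asked whether the profiles can be localized in space. For this question on the torus, see \cite{NR,FD}; for the number of actuators needed for stabilization, see \cite{ST}. To our knowledge, no \emph{exact} controllability result with finitely many fixed profiles was known for the Navier-Stokes equations, even locally and with three components.

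\subsection{Failure of the linear test}
For a force $(0,0,v)$, the Stokes system fails to be controllable in some special domains \cite{LZ}. For a force $(0,0,hb)$, it fails to be null controllable for \emph{every} $\Omega$ and \emph{every} $b$. Indeed, null controllability would imply that no Stokes eigenfunction is orthogonal to $be$, so that the eigenvalues $\lambda_k$ would be simple. The controls steering the eigenfunctions to $0$ would then provide a family biorthogonal to $(e^{-\lambda_kt})_k$ in $L^2(0,T)$. But $\lambda_k=O(k^{2/3})$, hence $\sum1/\lambda_k=\infty$, and the M\"untz theorem excludes such a family.

We shall rely on the quadratic term alone. That quadratic terms and oscillating inputs can restore infinitely many directions was shown by Beauchard and Marbach \cite{BM}, for specially designed one-dimensional parabolic equations.

\subsection{Plan of the article and outline of the proof}
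\begin{itemize}
\item If $h$ oscillates at a frequency $N$, the fluid responds with a field $W$ which retains the spatial frequencies of the profile below $\sqrt N$. The convective term produces the mean force $-\dv\re(W\otimes\overline W)$, which depends on $N$. In Section~\ref{secprofile} we choose $b$ so that the Leray projection of $be$ is a stationary weak solution of the Euler equations; the mean force then vanishes in the limit $N\to\infty$. For a sequence of scales $\kappa$, we insert in $b$ about $(\log\kappa)^{39/20}$ wave packets with frequencies in $[\kappa,\kappa^2]$, each carrying a prescribed stress. Because $39/20<2$, any combination of these stresses can be selected by $h$ at a cost $\kappa^{o(1)}$.
\item In Section~\ref{seclinear} we show that these stresses are numerous enough to divide a solution of the linearized system by $\exp((\log\kappa)^{5/8})$ in a time $(\log\kappa)^{-5/12}$.
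\item In Section~\ref{seclocal} we transfer this decay to \eqref{NS} and iterate it, in the spirit of Lebeau and Robbiano \cite{LR}. Passing from one scale to the next takes a time of order $(\log\kappa)^{-1/24}$, up to a slowly growing factor, and these times are summable. This proves (ii), without using \cite{CL,HLZ,LLWZ,HLZZ}.
\item In Section~\ref{secglobal} we imitate large controls. Together with a theorem of \cite{LLWZ}, this gives (i) and (iii).
\end{itemize}
The realization of a symmetric stress by waves driven by a force of fixed direction, and its use in an iteration, appear in \cite[Section 3.1]{HLZZ}; see also \cite{LLWZ}. There the waves are chosen after the data, whereas here they must all be contained in one function $b$.

\section{Constructing a relevant profile}\label{secprofile}
\subsection{Definitions and notations}
We denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the norm and the scalar product of $L^2$, by $P$ the Leray projector, by $A$ the Stokes operator, and by $\Sym$ the space of real symmetric $3\times3$ matrices. For $\alpha\geqslant0$, let $V_\alpha:=D(A^{\alpha/2})$ and let $V_{-\alpha}$ be its dual. We set
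$$X:=V_{3/4}\subset L^4(\Omega)^3,\qquad Y:=V_{-11/10},\qquad \cN(y,z):=\tfrac12P\dv(y\otimes z+z\otimes y),$$
where $P\dv S$ is the linear form $z\mapsto-\int_\Omega S:\nabla z$. Since $H^{1/10}\subset L^{15/7}$,
\begin{equation}\label{basic}
\|P\dv S\|_Y\leqslant C\|S\|_{L^{15/8}},\quad\|\cN(y,z)\|_Y\leqslant C\|y\|_{L^4}\|z\|_{L^4},\quad\|e^{-tA}\|_{Y\to X}\leqslant Ct^{-37/40}.
\end{equation}
The Navier-Stokes system with a force $f$ reads $y_t+Ay+\cN(y,y)=Pf$. We use three classical facts (see \cite{So,Te}).
\begin{itemize}
\item[(F1)] The set of $(y^0,f)\in V\times L^2(Q)^3$ giving a strong solution on $[0,T]$ is open, and $y\in\mathcal E$ depends continuously on $(y^0,f)$.
\item[(F2)] For such data, a local strong solution can be continued as long as it is bounded in $L^4(\Omega)^3$. Solutions of Duhamel's equation in $C([0,T],X)$ are unique by \eqref{basic}; they are therefore strong when $(y^0,f)\in V\times L^2(Q)^3$.
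\item[(F3)] Free trajectories are of class $C^\infty$ on $(0,T]\times\overline\Omega$.
\end{itemize}

Let $\cO_r:=\{|x-x_0|<rr_0\}$, where $x_0$ and $r_0$ are such that $\overline{\cO_3}\subset\omega$. Our scales are $\kappa_{n+1}=\kappa_n^d$, where the integer $d\geqslant2$ and the large number $\kappa_1$ are fixed below. We usually omit the index $n$, and we put
\begin{equation}\label{param}
L:=\log\kappa,\qquad \ell:=L^{-13/20},\qquad s:=L^{5/8},\qquad\tau:=L^{-5/12}=s^{-2/3}.
\end{equation}
The symbol $\kappa^{o(1)}$ stands for a quantity which, for each $\epsilon>0$, is at most $\kappa^\epsilon$ when $n$ is large. How large may depend on $\Omega$, on the reference trajectory and on the number of derivatives involved. For instance, $L^C$ and $e^{Cs}$ are $\kappa^{o(1)}$.

Fix a nonnegative $\chi\in C_c^\infty((-1,1)^3)$ with $\sum_{m\in\mathbb Z^3}\chi(x-m)=1$. Let $\chi_m(x):=\chi(x/\ell-m)$, for those $m$ such that the cube $\ell(m+(-1,1)^3)$ meets $\cO_1$. These cubes lie in $\cO_{3/2}$ if $\kappa_1$ is large. The \emph{stresses of scale $\kappa$}, denoted $S_1,\dots,S_M$, are the tensors
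$$\chi_mF\quad\text{and}\quad\ell(\partial_i\chi_m)F,$$
where $1\leqslant i\leqslant3$ and $F$ runs through a fixed basis of $\Sym$. One has $M\leqslant CL^{39/20}$. For $0\leqslant j,l\leqslant M$ we define
\begin{equation}\label{freq}
k_l:=\kappa^{1+l/M},\qquad N_j:=k_j^2,\qquad\theta_{jl}:=\frac{k_j^4}{k_j^4+k_l^4}.
\end{equation}
For large $\kappa$, the $k_l$ are $\kappa^{1/2}$-separated, and the $N_j$ are $\kappa$-separated and lie in $[\kappa^2,\kappa^4]$. Finally, we define one more tensor $S_0$ by
\begin{equation}\label{baseline}
\sum_{j=0}^M\sum_{l=0}^M\theta_{jl}S_l=0.
\end{equation}
As $\theta_{00}=1/2$, we have $\|S_l\|_{L^\infty}\leqslant CL^4$ and $\|S_l\|_{C^k}\leqslant\kappa^{o(1)}$ for all $l\geqslant0$ and all $k$.

\subsection{The profile}
\begin{Proposition}\label{profile}
There exist $d$, $\kappa_1$, $\varepsilon_0>0$ and $b\in L^2(\R^3)$ supported in $\overline{\cO_3}$, depending only on $\cO_3$, with the following property. Let
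$$B:=P(be),\qquad W_j:=\ii N_j(\ii N_j+A)^{-1}B.$$
Then, for all large $n$ and all $0\leqslant j\leqslant M$,
\begin{gather}
\|W_j\|_{L^4}\leqslant C\kappa^{1/200},\label{WL4}\\
\Big\|P\dv\Big(\re(W_j\otimes\overline{W_j})-L^{-10}\sum_{l=0}^M\theta_{jl}S_l\Big)\Big\|_Y\leqslant C\kappa^{-\varepsilon_0}.\label{drift}
\end{gather}
\end{Proposition}

For $\varphi\in H^2(\R^3)$ supported in $\overline{\cO_3}$, the field $\Pi\varphi:=e\Delta\varphi-\nabla\partial_3\varphi$ is divergence-free. Hence
\begin{equation}\label{Pi}
\Pi\varphi=P(e\Delta\varphi),\qquad\|\Pi\varphi\|\leqslant\|\Delta\varphi\|,\qquad\|\Pi\varphi\|_{V_{-1}}\leqslant C\|\nabla\varphi\|.
\end{equation}
If $|\xi|=1$, then $\Pi(G(\xi\cdot x))=G''(\xi\cdot x)(e-\xi_3\xi)$. Take an orthonormal basis $(f_i)$ such that none of the six vectors $u_\nu=(f_i\pm f_j)/\sqrt2$, $i<j$, is parallel or orthogonal to $e$. Put
$$\eta_\nu:=(e\cdot u_\nu)u_\nu,\qquad\xi_\nu:=(e-\eta_\nu)/|e-\eta_\nu|.$$
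Then $e-(\xi_\nu)_3\xi_\nu=\eta_\nu$ and $\xi_\nu\cdot\eta_\nu=0$, and no two of the $\xi_\nu$ are parallel. The $u_\nu\otimes u_\nu$ form a basis of $\Sym$ and their sum is $2I$. So there are linear forms $\gamma_\nu$ and a constant $C_0$ such that, for $R\in\Sym$,
\begin{equation}\label{geom}
R=\sum_{\nu=1}^6\gamma_\nu(R)\,\eta_\nu\otimes\eta_\nu,\qquad\gamma_\nu(\varrho I+R)\geqslant\varrho/C_0\quad\text{if }\varrho\geqslant C_0|R|.
\end{equation}

A \emph{subsolution in $\cO_r$} is a pair $(\varphi,R)\in C_c^\infty(\cO_r)\times C_c^\infty(\cO_r,\Sym)$ such that $\dv(\Pi\varphi\otimes\Pi\varphi+R)$ is a gradient. The next lemma is proved in Appendix~\ref{app}.

\begin{Lemma}\label{CI}
There are an integer $q\geqslant1$ and constants $\Gamma_0$, $C$, depending only on $\cO_3$, with the following property. Let $\Gamma\geqslant\Gamma_0$, let $2\leqslant r\leqslant3-1/\Gamma$, and let $(\varphi,R)$ be a subsolution in $\cO_r$ with $\|\Pi\varphi\|_{C^2}+\|R\|_{C^1}\leqslant\Gamma$. Then there is a subsolution $(\varphi',R')$ in $\cO_{r+1/\Gamma}$ such that
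\begin{gather*}
\|\Pi\varphi'\|_{C^2}+\|R'\|_{C^1}\leqslant\Gamma^q,\qquad\|R'\|_{L^{15/8}}+\|\nabla(\varphi'-\varphi)\|\leqslant1/\Gamma,\\
\|\Delta(\varphi'-\varphi)\|^2\leqslant C(\|R\|_{L^1}+1/\Gamma).
\end{gather*}
\end{Lemma}

\pf{Proposition~\ref{profile}}
\emph{Step 1: the induction.} Let $\varepsilon_0:=1/(200q)$ and $d:=2000q$, so that $\kappa_{n+1}^{\varepsilon_0}=\kappa_n^{10}$. Let $r_1:=2$ and $r_{n+1}:=r_n+\kappa_n^{-10}<3$. Starting from $(0,0)$, we construct subsolutions $(\varphi_n,R_n)$ in $\cO_{r_n}$ such that $U_n:=\Pi\varphi_n$ satisfies
\begin{equation}\label{induc}
\|U_n\|_{C^2}+\|R_n\|_{C^1}\leqslant\kappa_n^{1/200},\qquad\|R_n\|_{L^{15/8}}\leqslant\kappa_n^{-\varepsilon_0}.
\end{equation}
Assume that $(\varphi_n,R_n)$ is given. Fix $\chi_*\in C_c^\infty(\cO_2)$ equal to $1$ on $\cO_{3/2}$, let $\varrho:=C_0(1+\max_l\|S_l\|_{L^\infty})$, and set
$$\alpha_{l\nu}:=L^{-5}\chi_*\,\gamma_\nu(\varrho I+S_l)^{1/2},\qquad\psi_{n,l}:=-\frac{\sqrt2}{k_l^2}\sum_\nu\alpha_{l\nu}\cos(k_l\xi_\nu\cdot x),\qquad\psi_n:=\sum_{l=0}^M\psi_{n,l}.$$
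We have $|\alpha_{l\nu}|\leqslant CL^{-3}$ and $\|\alpha_{l\nu}\|_{C^k}\leqslant\kappa^{o(1)}$. By \eqref{geom},
\begin{equation}\label{packstress}
\sum_\nu\alpha_{l\nu}^2\,\eta_\nu\otimes\eta_\nu=L^{-10}(\chi_*^2\varrho I+S_l).
\end{equation}
The packet $w_l:=\Pi\psi_{n,l}$ differs uniformly by at most $\kappa^{-1+o(1)}$ from
$$w_l^0:=\sqrt2\sum_\nu\alpha_{l\nu}\cos(k_l\xi_\nu\cdot x)\,\eta_\nu.$$
Moreover $\|\Delta\psi_n\|\leqslant C/L$ and $\|\nabla\psi_n\|\leqslant\kappa^{-1+o(1)}$. With $w:=\Pi\psi_n$, the pair
$$(\varphi_n+\psi_n,\ R_n-U_n\otimes w-w\otimes U_n-w\otimes w)$$
is a subsolution in $\cO_{r_n}$. If $\kappa_1$ is large, it satisfies the hypothesis of Lemma~\ref{CI} with $\Gamma=\kappa_n^{10}$. We define $(\varphi_{n+1},R_{n+1})$ as the subsolution given by this lemma. It satisfies \eqref{induc} at the rank $n+1$.

The stress to which we applied the lemma has $L^1$ norm at most $C(1+\|\Delta\varphi_n\|)/L_n$. Hence
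$$\|\Delta(\varphi_{n+1}-\varphi_n)\|\leqslant C(1+\|\Delta\varphi_n\|)L_n^{-1/2}.$$
Since $L_n=d^{n-1}L_1$, the sequence $(\Delta\varphi_n)$ is bounded in $L^2$, and then convergent. Let $\varphi$ be the limit of $\varphi_n$ in $H^2$ and let $b:=\Delta\varphi$. Then $B=\Pi\varphi$. Summing the estimates on the gradients of the later increments, we get
\begin{equation}\label{tail}
\|\nabla(\varphi-\varphi_n-\psi_n)\|\leqslant C\kappa_n^{-10}.
\end{equation}

\emph{Step 2: the response at the frequency $N_j$.} Let $m_j(\lambda):=\ii N_j/(\ii N_j+\lambda)$, so that $W_j=m_j(A)B$ and $|m_j(k_l^2)|^2=\theta_{jl}$. We treat separately the three terms of
$$B=U_n+\sum_lw_l+\Pi(\varphi-\varphi_n-\psi_n).$$
By the spectral theorem, \eqref{induc}, \eqref{Pi} and \eqref{tail},
$$\|m_j(A)U_n-U_n\|_{V_1}\leqslant N_j^{-1/2}\|AU_n\|\leqslant\kappa^{-1/2},\qquad\|m_j(A)\Pi(\varphi-\varphi_n-\psi_n)\|_{V_1}\leqslant CN_j\kappa^{-10}\leqslant\kappa^{-1/2}.$$
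Since $w_l$ is compactly supported, $(A-k_l^2)w_l=-(\Delta+k_l^2)w_l$. This field has norm at most $\kappa^{o(1)}k_l$ in $H$ and $\kappa^{o(1)}k_l^2$ in $V$, hence at most $\kappa^{o(1)}k_l^{7/4}$ in $X$. The identity
$$m_j(A)w_l-m_j(k_l^2)w_l=-(\ii N_j+k_l^2)^{-1}m_j(A)(A-k_l^2)w_l$$
shows that its left-hand side has norm at most $\kappa^{-1/4+o(1)}$ in $X$. Altogether,
\begin{equation}\label{Wexp}
\Big\|W_j-U_n-\sum_lm_j(k_l^2)w_l^0\Big\|_{L^4}\leqslant\kappa^{-1/4+o(1)},
\end{equation}
and \eqref{WL4} follows.

\emph{Step 3: the mean stress.} By \eqref{Wexp} and \eqref{packstress}, $\re(W_j\otimes\overline{W_j})$ is the sum of
$$U_n\otimes U_n+L^{-10}\sum_l\theta_{jl}(\chi_*^2\varrho I+S_l),$$
of a tensor of norm at most $\kappa^{-1/5}$ in $L^2$, and of $\kappa^{o(1)}$ terms $a(x)e^{\ii k\cdot x}$. In the latter, $a$ is compactly supported, $\|a\|_{C^1}\leqslant\kappa^{1/200+o(1)}$ and $|k|\geqslant\kappa^{1/2}$. The norm of $P\dv(ae^{\ii k\cdot x})$ is at most $C\|a\|_{C^1}$ in $V_{-1}$ and, after an integration by parts, at most $C\|a\|_{C^1}/|k|$ in $V_{-2}$. It is therefore at most $C\|a\|_{C^1}\kappa^{-1/20}$ in $Y$. Finally, $P\dv$ annihilates the scalar matrices, and $P\dv(U_n\otimes U_n)=-P\dv R_n$. We obtain \eqref{drift} from \eqref{basic} and \eqref{induc}.
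\cqfd

\subsection{Selecting the stresses}
From now on, $b$ is the profile of Proposition~\ref{profile}.

\begin{Lemma}\label{select}
For each $n$, let $\delta>0$ and $\zeta_1,c_1,\dots,c_M\in C_c^\infty(\R)$ be given, with $\zeta_1=1$ on the supports of the $c_l$. Assume that $\|\zeta_1\|_{C^k}\leqslant\kappa^{o(1)}$ and $\|c_l\|_{C^k}\leqslant\kappa^{o(1)}\delta$ for every $k$. Then there are real smooth functions $a_0,\dots,a_M$, supported in the support of $\zeta_1$, such that $\|a_j\|_{C^k}\leqslant\kappa^{o(1)}\delta^{1/2}$ for every $k$ and
$$\sup_t\Big\|P\dv\Big(\sum_{j=0}^Ma_j(t)^2\re(W_j\otimes\overline{W_j})-\sum_{l=1}^Mc_l(t)S_l\Big)\Big\|_Y\leqslant\kappa^{-\varepsilon_0+o(1)}\delta.$$
\end{Lemma}

\pf{Lemma~\ref{select}}
Let $x_j:=k_j^4$. By the formula for the inverse of the Cauchy matrix $(1/(x_j+x_l))$, the matrix $\theta$ is invertible and
$$(\theta^{-1})_{lj}=\frac{4x_l}{x_j+x_l}\,p_jp_l,\qquad p_j:=\prod_{i\neq j}\frac{x_j+x_i}{x_j-x_i}.$$
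Since $x_{j+1}/x_j=e^{4L/M}$,
$$\log|p_j|\leqslant2\sum_{i\geqslant1}\log\coth\frac{2Li}M\leqslant\frac ML\int_0^\infty\log\coth u\,du\leqslant CL^{19/20}.$$
The entries of $\theta^{-1}$ are thus bounded by $\kappa^{o(1)}$. Put $c_0:=0$ and solve $\sum_j\beta_j(t)\theta_{jl}=L^{10}c_l(t)$ for $0\leqslant l\leqslant M$. Then $\|\beta_j\|_{C^k}\leqslant\kappa^{o(1)}\delta$. Define
$$\beta_*:=\delta+2\max_j\|\beta_j\|_{L^\infty},\qquad a_j:=\zeta_1(\beta_*+\beta_j)^{1/2}.$$
The bounds on $a_j$ follow from $\beta_*+\beta_j\geqslant\delta/2$. By \eqref{baseline}, the constant $\beta_*$ does not contribute to $L^{-10}\sum_{j,l}a_j^2\theta_{jl}S_l$, and this sum equals $\sum_lc_lS_l$. We conclude with \eqref{drift}.
\cqfd

\section{Control of the linearized system by finitely many stresses}\label{seclinear}
Let $\widehat y$ be a free trajectory. We work on an interval of length $\tau$ contained in $[T/2,T]$, which we translate to $[0,\tau]$. By (F3), the estimates below are uniform with respect to its position. Consider
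\begin{equation}\label{lin}
w_t+Aw+2\cN(\widehat y,w)=-\sum_{l=1}^Mc_l(t)P\dv S_l,\qquad w(0)=w^0.
\end{equation}

\begin{Proposition}\label{lincontrol}
There exists $\varepsilon\in(0,1/8)$ such that, for all large $n$ and all $w^0\in H$, one can find $c_1,\dots,c_M\in C_c^\infty(\varepsilon\tau,(1-\varepsilon)\tau)$ satisfying
$$\|w(\tau)\|\leqslant e^{-s}\|w^0\|,\qquad\|c_l\|_{C^k}\leqslant\kappa^{o(1)}\|w^0\|\quad\text{for every }k.$$
\end{Proposition}

\subsection{The adjoint system}
With $E:=\frac12(\nabla z+\nabla z^T)$, the adjoint system is
\begin{equation}\label{adj}
-z_t+Az=2P(E\widehat y),\qquad z(\tau)\in H.
\end{equation}
Its solutions satisfy the usual smoothing estimates
\begin{equation}\label{smooth}
\|\partial_t^jz(t)\|_{H^k}\leqslant C_{j,k}(t'-t)^{-j-k/2}\|z(t')\|\qquad(0\leqslant t<t'\leqslant\tau).
\end{equation}
For $k=0$ these are weighted energy estimates for the time derivatives of \eqref{adj}. The other cases follow from the regularity theory of the stationary Stokes system and interpolation.

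As in \cite[Lemma 2.1]{HLZZ}, we eliminate the pressure by considering $G:=\Delta z=2\dv E$. The operator $\Delta-\nabla\dv$ annihilates gradients, and it maps the $j$-th column $\partial_jz+\nabla z^j$ of $2E$ to $\partial_jG$. Applying it to \eqref{adj}, we get the pointwise inequalities
\begin{equation}\label{EG}
|G_t+\Delta G|\leqslant C(|\nabla G|+|E|+|\nabla E|),\qquad|\Delta E|\leqslant C|\nabla G|.
\end{equation}

\begin{Remark}
Apart from the boundary condition, every rigid motion solves the adjoint system, whatever $\widehat y$ is. This is why we observe $E$ rather than $\nabla z$. The rotation $z=(-x_2,x_1,0)$, whose third component vanishes, also seems to contradict the algebraic solvability asserted in Proposition~2 of the arXiv version of \cite{CL}. We do not use that proposition.
\end{Remark}

We recall the Carleman estimate of Fursikov and Imanuvilov \cite{FI}, in the form given in \cite[Lemma 1.3]{FG}, with the second large parameter fixed. There exist $\phi\in C^2(\overline\Omega)$, equal to a constant $\phi_0>0$ on $\partial\Omega$ and such that $\phi-\phi_0\geqslant c\dist(\cdot,\partial\Omega)$, and constants $K_0>\max\phi$ and $C$, with the following property. Let $\tau\leqslant1$, $s\geqslant C/\tau$ and
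$$\varpi(t):=\frac{\tau^2}{t(\tau-t)},\qquad\rho(t,x):=e^{-s\varpi(t)(K_0-\phi(x))}.$$
Then, for every $u\in C_c^\infty((0,\tau)\times\Omega)$,
\begin{equation}\label{carlp}
\iint\rho^2\big((s\varpi)^3|u|^2+s\varpi|\nabla u|^2\big)\leqslant C\iint\rho^2|u_t+\Delta u|^2+C\int_0^\tau\!\!\int_{\cO_1}\rho^2(s\varpi)^3|u|^2.
\end{equation}
Take $\tau=1$, $s=\sigma/4$ and $u=f(\sqrt s(t-1/2))v(x)$, where $f$ is a fixed test function. This gives, for large $\sigma$ and $v\in C_c^\infty(\Omega)$,
\begin{equation}\label{carle}
\int e^{2\sigma\phi}(\sigma^3|v|^2+\sigma|\nabla v|^2)\leqslant C\int e^{2\sigma\phi}|\Delta v|^2+C\sigma^3\int_{\cO_1}e^{2\sigma\phi}|v|^2.
\end{equation}

We return to the values \eqref{param} of $s$ and $\tau$, for which $s\tau\to\infty$. Fix $\varepsilon\in(0,1/8)$ such that
\begin{equation}\label{eps}
(K_0-\max\phi)/\varepsilon\geqslant11K_0+3.
\end{equation}
Let $\zeta(t):=\zeta_0(t/\tau)$, where $\zeta_0\in C_c^\infty(\varepsilon,1-\varepsilon)$ takes values in $[0,1]$ and equals $1$ on $[2\varepsilon,1-2\varepsilon]$.

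\subsection{An observability inequality}
The last term of the next inequality is of the kind met with discrete Carleman estimates \cite{BHL}.

\begin{Lemma}\label{obs}
There exists $C_1$ such that, for all large $n$, every solution of \eqref{adj} satisfies
\begin{equation}\label{obsineq}
\|z(0)\|^2\leqslant e^{C_1s}\int_0^\tau\zeta^2\sum_{l=1}^M(S_l,E)^2\,dt+e^{-2s}\|z(\tau)\|^2.
\end{equation}
\end{Lemma}

\pf{Lemma~\ref{obs}}
We may assume that $\|z(\tau)\|<e^s\|z(0)\|$. The energy estimate gives $\|z(t)\|\leqslant C\|z(t')\|$ for $t\leqslant t'$, so $z(t)$ never vanishes.

\emph{Step 1: the solution does not concentrate at the boundary.} Following \cite{BT}, let $\Lambda:=\|\nabla z\|^2/\|z\|^2$. With $F:=2P(E\widehat y)$, we have $|(F,z)|\leqslant C\|z\|^2$ and $\|F\|\leqslant C\|\nabla z\|$. Hence
$$\Big|\frac d{dt}\log\|z\|-\Lambda\Big|\leqslant C,\qquad\Lambda'=\frac{2\|Az-\Lambda z\|^2-2(Az-\Lambda z,F)}{\|z\|^2}\geqslant-C\Lambda.$$
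The first inequality gives $\int_0^\tau\Lambda\leqslant s+C$. The second then gives $\Lambda\leqslant C\lambda$ on $[0,(1-\varepsilon/2)\tau]$, where $\lambda:=s/\tau=s^{5/3}$. Consequently, for $t\leqslant(1-\varepsilon)\tau$, we have $\|z(t+1/\lambda)\|\leqslant C\|z(t)\|$. By \eqref{smooth},
\begin{equation}\label{bern}
\|z(t)\|_{H^k}\leqslant C_k\lambda^{k/2}\|z(t)\|\qquad(t\leqslant(1-\varepsilon)\tau).
\end{equation}
Interpolation and the inequalities of Korn and Poincar\'e give, for the same $t$,
$$\|E\|_{H^1}\leqslant C\|z\|_{H^1}^{19/20}\|z\|_{H^{21}}^{1/20}\leqslant C\lambda^{21/40}\|E\|=Cs^{7/8}\|E\|.$$
Let $\Omega':=\{x\in\Omega\mid\dist(x,\partial\Omega)>s^{-9/10}\}$. By the trace inequality on the surfaces parallel to $\partial\Omega$,
$$\int_{\Omega\setminus\Omega'}|E|^2\leqslant Cs^{-9/10}\|E\|\|E\|_{H^1}\leqslant Cs^{-1/40}\|E\|^2.$$
Therefore, for large $n$,
\begin{equation}\label{inside}
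\int_{\Omega'}|E(t)|^2\geqslant c\|z(t)\|^2\qquad(t\leqslant(1-\varepsilon)\tau).
\end{equation}

\emph{Step 2: the Carleman estimates.} Let $\psi\in C_c^\infty(\Omega)$ be equal to $1$ where $\dist(x,\partial\Omega)\geqslant1/s$, with derivatives of order $k$ bounded by $C_ks^k$. Let $\rho_0(t)$ be the value of $\rho$ on $\partial\Omega$. Put $\widetilde G:=\zeta\psi G$, $\widetilde E:=\zeta\psi E$ and
$$\mathcal I:=\iint\rho^2\big(s^3|\widetilde G|^2+s|\nabla\widetilde G|^2+s^4|\widetilde E|^2+s^2|\nabla\widetilde E|^2\big),\qquad\mathcal J:=\int_0^\tau\zeta^2\rho_0^2\|z\|^2.$$
On the support of $\zeta$ we have $4\leqslant\varpi\leqslant C$. Apply \eqref{carlp} to $\widetilde G$. Apply \eqref{carle} to $\widetilde E(t)$ with $\sigma=s\varpi(t)$, multiply by a small constant times $se^{-2s\varpi K_0}$, integrate in time, and add the two estimates. The terms coming from the right-hand sides of \eqref{EG} are absorbed.

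The terms containing derivatives of $\psi$ are supported where $\rho\leqslant C\rho_0$. By \eqref{bern}, they are bounded by $s^C\mathcal J$. On the support of $\zeta'$ we have $\varpi\geqslant1/(2\varepsilon)$. By \eqref{eps} and \eqref{bern}, the term containing $\zeta'$ is bounded by $s^Ce^{-(11K_0+3)s}\|z(\tau)\|^2$. We arrive at
\begin{equation}\label{I}
\mathcal I\leqslant C\int_0^\tau\!\!\int_{\cO_1}\rho^2(s^3|\widetilde G|^2+s^4|\widetilde E|^2)+s^C\mathcal J+s^Ce^{-(11K_0+1)s}\|z(0)\|^2.
\end{equation}

\emph{Step 3: absorption.} Since $s\ell\to0$, the weight $\rho\leqslant1$ varies by a bounded factor on each cube $\ell(m+(-1,1)^3)$, for $t$ in the support of $\zeta$. The Poincar\'e inequality on these cubes yields
$$\int_{\cO_1}\rho^2|u|^2\leqslant C\ell^2\int_{\cO_2}\rho^2|\nabla u|^2+C\ell^{-3}\sum_m\Big|\int\chi_mu\Big|^2.$$
The components of $\int\chi_mE$ and of $\int\chi_mG=-2\int E\nabla\chi_m$ are combinations of the $(S_l,E)$. Thus the first term on the right of \eqref{I} is at most
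$$C(s\ell)^2\mathcal I+s^C\int_0^\tau\zeta^2\sum_l(S_l,E)^2,$$
and $C(s\ell)^2\mathcal I$ is absorbed. On $\Omega'$ we have $\psi=1$ and $\rho\geqslant e^{cs^{1/10}}\rho_0$. By \eqref{inside}, $\mathcal I\geqslant ce^{cs^{1/10}}\mathcal J$, so that $s^C\mathcal J$ is absorbed too. Lastly, $\varpi\leqslant16/3$ on $[\tau/4,3\tau/4]$, whence $\mathcal J\geqslant c\tau e^{-11K_0s}\|z(0)\|^2$. This absorbs the last term of \eqref{I} and proves \eqref{obsineq}.
\cqfd

\pf{Proposition~\ref{lincontrol}}
Let $\mathfrak q(z(\tau))$ be the right-hand side of \eqref{obsineq}, which is a coercive quadratic form on $H$. Let $z$ minimize $\frac12\mathfrak q(z(\tau))+(w^0,z(0))$. Then $\mathfrak q(z(\tau))=-(w^0,z(0))$, and \eqref{obsineq} gives $\mathfrak q(z(\tau))\leqslant\|w^0\|^2$. In particular $\|z(\tau)\|\leqslant e^s\|w^0\|$. Put $c_l:=e^{C_1s}\zeta^2(S_l,E)$. The Euler-Lagrange equation and the duality between \eqref{lin} and \eqref{adj} show that $w(\tau)=-e^{-2s}z(\tau)$. The bounds on $c_l$ follow from \eqref{smooth}.
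\cqfd

\section{Local controllability of the nonlinear system}\label{seclocal}
\subsection{Oscillating forces}
Let $N\geqslant1$ and let $N_j\geqslant N$ be finitely many $N$-separated frequencies. Let $a_j\in C_c^\infty(0,T)$ be real, let $B_j\in H$, and let $W_j:=\ii N_j(\ii N_j+A)^{-1}B_j$. We set
\begin{align*}
g&:=-\sqrt2\sum_jN_ja_j(t)\sin(N_jt)B_j,&\cM&:=\sum_ja_j^2\,P\dv\re(W_j\otimes\overline{W_j}),\\
W&:=\sqrt2\sum_ja_j(t)\re(e^{\ii N_jt}W_j),&W^\flat&:=\sqrt2\sum_ja_j'(t)\re(e^{\ii N_jt}W_j),
\end{align*}
and $\cA:=\sum_j\|a_j\|_{C^2}\|W_j\|_{L^4}$. One has $W_t+AW=g+W^\flat$. When the $N_j$ are given by \eqref{freq} and $B_j=B$ for all $j$, we can take $N=\kappa$, and $g=P(hbe)$ with
\begin{equation}\label{h}
h(t)=-\sqrt2\sum_jN_ja_j(t)\sin(N_jt).
\end{equation}

Let $\cZ:=C^{1/40}([0,T],X)$. Interpolating between $C([0,T],V)$ and $C^{1/2}([0,T],H)$, one sees that $\mathcal E\subset\cZ$. For $\overline y\in\mathcal E$, we denote by $\cK F$ the solution of $v_t+Av+2\cN(\overline y,v)=F$, $v(0)=0$.

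\begin{Lemma}\label{osc}
With $C$ depending only on $\Omega$ and on upper bounds for $T$ and $\|\overline y\|_{\cZ}$, one has $\|\cK F\|_{\cZ}\leqslant C\|F\|_{L^\infty((0,T),Y)}$ and, for $v\in\cZ$,
\begin{gather*}
\|\cK\cN(W,v)\|_{\cZ}\leqslant CN^{-1/80}\cA\|v\|_{\cZ},\qquad\|\cK W^\flat\|_{\cZ}\leqslant CN^{-1/80}\cA,\\
\|\cK(\cN(W,W)-\cM)\|_{\cZ}\leqslant CN^{-1/80}\cA^2.
\end{gather*}
\end{Lemma}

\pf{Lemma~\ref{osc}}
Let $\cK_0$ be the operator corresponding to $\overline y=0$. Since $37/40+1/20<1$, it maps $L^\infty((0,T),Y)$ continuously to $C^{1/20}([0,T],X)$. The first estimate follows from \eqref{basic} and the singular Gronwall lemma.

Each of the three other sources is a sum of terms $e^{\ii\mu t}F(t)$, with $|\mu|\geqslant N$, $F\in C^{1/40}([0,T],Y)$ and $F(0)=0$. By \eqref{basic}, the sum of the norms of these $F$ is at most $C\cA\|v\|_{\cZ}$, $C\cA$ and $C\cA^2$ respectively. Let $F$ have norm one and let $u:=\cK_0(e^{\ii\mu t}F)$. Extend $F$ and $u$ by zero for $t<0$, and put $t_*:=\pi/|\mu|$. Then
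$$u+u(\cdot-t_*)=\cK_0\big(e^{\ii\mu t}(F-F(\cdot-t_*))\big).$$
This function and $u-u(\cdot-t_*)$ are both bounded in $X$ by $CN^{-1/40}$, and hence so is $u$. Interpolation with the bound in $C^{1/20}([0,T],X)$ gives $\|u\|_{\cZ}\leqslant CN^{-1/80}$. It remains to note that $\cK(e^{\ii\mu t}F)=u-2\cK\cN(\overline y,u)$.
\cqfd

\subsection{One step}
\begin{Lemma}\label{step}
Let $\widehat y$ be a free trajectory. For every integer $K\geqslant1$ there exists $n_K$ with the following property. Let $n\geqslant n_K$, $[t_0,t_0+2\tau]\subset[T/2,T]$ and $\kappa^{-K}\leqslant\delta\leqslant\kappa^{-1}$. Let $y(t_0)\in V$ satisfy $\|y(t_0)-\widehat y(t_0)\|_X\leqslant\delta$. Then there is $h\in C_c^\infty(t_0,t_0+2\tau)$ such that the solution of \eqref{NS} is strong on $[t_0,t_0+2\tau]$ and
\begin{gather*}
\|(y-\widehat y)(t_0+2\tau)\|_X\leqslant e^{-s/2}\delta,\qquad\sup_{[t_0,t_0+2\tau]}\|y-\widehat y\|_{L^4}\leqslant\kappa^{-1/4},\\
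\|h\|_{C^m}\leqslant\kappa^{4m+5}\delta^{1/2}\quad(m\leqslant K).
\end{gather*}
\end{Lemma}

\pf{Lemma~\ref{step}}
Translate $t_0$ to $0$ and take $\overline y=\widehat y$ in the definition of $\cK$. We write $|\cdot|_X$ for the norm of $C([0,2\tau],X)$. Apply Proposition~\ref{lincontrol} to $w^0:=y(0)-\widehat y(0)$, and solve \eqref{lin} on $[0,2\tau]$, the $c_l$ being extended by zero. By \eqref{basic} and the parabolic smoothing on $[\tau,2\tau]$,
\begin{equation}\label{west}
|w|_X\leqslant\kappa^{o(1)}\delta,\qquad\|w(2\tau)\|_X\leqslant C\tau^{-1}e^{-s}\delta.
\end{equation}
Apply Lemma~\ref{select} with $\zeta_1$ supported in $(\varepsilon\tau/2,(1-\varepsilon/2)\tau)$, and define $h$ by \eqref{h}. The bound on $h$ follows from $N_j\leqslant\kappa^4$. By \eqref{WL4}, $\cA\leqslant\kappa^{1/200+o(1)}\delta^{1/2}$.

Let $y_1:=\cK g$ be the linear response to $h$. For every solution of \eqref{adj},
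$$(y_1(\tau),z(\tau))=\int_0^\tau h(t)(B,z(t))\,dt.$$
Integrate by parts $K+2$ times, using \eqref{smooth} and $N_j\geqslant\kappa^2$. We get $\|y_1(\tau)\|\leqslant\kappa^{-2K-2+o(1)}\leqslant\kappa^{-1}\delta$, and then
\begin{equation}\label{y1}
\|y_1(2\tau)\|_X\leqslant C\tau^{-1}\kappa^{-1}\delta.
\end{equation}
On the other hand, $y_1-W=-\cK(W^\flat+2\cN(\widehat y,W))$. By Lemma~\ref{osc} and \eqref{west}, $u:=w+y_1-W$ satisfies
$$|u|_X\leqslant\kappa^{o(1)}\delta+C\kappa^{-1/80}\cA.$$

The function $y=\widehat y+w+y_1+v$ solves \eqref{NS} if
$$v=-\cK\big[\cN(W,W)-\cM\big]-\cK\Big[\cM-\sum_lc_lP\dv S_l\Big]-\cK\big[\cN(2W+u+v,u+v)\big].$$
By Lemmas~\ref{select} and~\ref{osc}, the norm of the right-hand side at $v=0$ is at most
$$C\kappa^{-1/80}\cA^2+\kappa^{-\varepsilon_0+o(1)}\delta+C(\cA+|u|_X)|u|_X\leqslant\kappa^{-\varepsilon_1}\delta,\qquad\varepsilon_1:=\tfrac12\min(\varepsilon_0,1/400).$$
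Here we used $\delta\leqslant\kappa^{-1}$. On the ball $|v|_X\leqslant2\kappa^{-\varepsilon_1}\delta$, its Lipschitz constant is at most $C(\cA+|u|_X+\delta)$, which tends to $0$. So there is a solution $v$ in this ball, and $y$ is strong by (F2). The bound in $L^4$ follows from $y-\widehat y=W+u+v$. The bound at time $2\tau$ follows from \eqref{west}, \eqref{y1} and $s=o(L)$.
\cqfd

\subsection{Iteration}
\begin{Proposition}\label{local}
Let $\widehat y$ be a free trajectory, $m\in\mathbb N$ and $r>0$. There exists $\eta>0$ such that, if $y(T/2)\in V$ and $\|(y-\widehat y)(T/2)\|_X\leqslant\eta$, one can find $h\in C_c^\infty(T/2,T)$ with $\|h\|_{C^m}\leqslant r$ for which the solution of \eqref{NS} is strong on $[T/2,T]$ and equals $\widehat y$ near $T$.
\end{Proposition}

\pf{Proposition~\ref{local}}
Choose integers $1\leqslant K_n\leqslant n$, nondecreasing and tending to infinity so slowly that $n\geqslant n_{dK_{n+1}}$ for all large $n$. Put $\delta_n:=\kappa_n^{-K_n}$, so that $\delta_{n+1}=\kappa_n^{-dK_{n+1}}$.

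Suppose that $\|y-\widehat y\|_X\leqslant\delta_n$ at some time. We apply Lemma~\ref{step} repeatedly at the scale $\kappa_n$, with $K=dK_{n+1}$, until $\|y-\widehat y\|_X\leqslant\delta_{n+1}$. At most $1+2dK_{n+1}L_n/s_n$ steps are needed. By \eqref{param}, they take a time at most
$$Cn\,L_n\tau_n/s_n=Cn\,L_n^{-1/24}.$$
During these steps, $\|h\|_{C^k}\leqslant\kappa_n^{4k+5-K_n/2}$ for $k\leqslant K_n$.

As $L_n$ grows geometrically, these times are summable. Choose a large $n_*$ such that their sum over $n\geqslant n_*$ is less than $T/2$, and such that the bounds on $\|h\|_{C^m}$ are at most $r$ for $n\geqslant n_*$. Take $\eta:=\delta_{n_*}$. The steps accumulate at some time $T_*<T$. As $t\to T_*$, all the derivatives of $h$ tend to $0$, and $y-\widehat y\to0$ in $L^4$. We extend $h$ by zero and conclude with (F2).
\cqfd

\section{Proof of Theorem~\ref{main}}\label{secglobal}
To prove (ii), take $h=0$ on $[0,T/2]$, and use Proposition~\ref{local} and (F1). For large data we need the following result.

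\begin{Proposition}[{\cite[Theorems 1.3 and 1.4, Remark 1.3]{LLWZ}; see also \cite[Theorem 1.5]{HLZZ}}]\label{known}
Let $e'$ be a unit vector, $T>0$, $y^0,y^1\in V$ and $\eta>0$. There exists $v\in C_c^\infty((0,T)\times\cO_1)$ such that the solution with force $ve'$ issued from $y^0$ is strong on $[0,T]$ and satisfies $\|y(T)-y^1\|_V<\eta$. If $y^1=0$, one can require $y(T)=0$.
\end{Proposition}

We imitate these controls by means of the next lemma, a variant of the extension principle of \cite{AS,Sh}. The notations are those of Section~\ref{seclocal}.

\begin{Lemma}\label{aver}
Let $\overline y$ be a strong solution on $[0,T]$ with force $\overline f\in L^2(Q)^3$. There exist $c,C>0$ such that, if $f\in L^2(Q)^3$ and
$$\epsilon:=\|Pf-\cM-P\overline f\|_{L^\infty((0,T),Y)}+N^{-1/80}(\cA+\cA^2)\leqslant c,$$
then the solution with force $f+g$ issued from $\overline y(0)$ is strong on $[0,T]$, and $\|y(T)-\overline y(T)\|_X\leqslant C\epsilon$.
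\end{Lemma}

\pf{Lemma~\ref{aver}}
We look for $y=\overline y+W+v$. The equation for $v$ is
$$v=\cK\big[Pf-\cM-P\overline f-W^\flat-2\cN(W,\overline y)-(\cN(W,W)-\cM)-2\cN(W,v)-\cN(v,v)\big].$$
By Lemma~\ref{osc}, for $c$ small, the right-hand side is a contraction of a ball of radius $C\epsilon$ in $\cZ$. We conclude with (F2) and $W(0)=W(T)=0$.
\cqfd

Fix $y^0\in V$. For a closed subspace $\cF$ of $L^2(\Omega)^3$, let $\mathcal R(\cF)$ be the closure in $X$ of the set of states $y(T)$ reached from $y^0$ by strong solutions with forces in $L^2((0,T),\cF)$. Let $\mathcal R_b$ be the analogous set for \eqref{NS} with $h\in C_c^\infty(0,T)$. We identify $L^2(\cO_1)^3$ with a subspace of $L^2(\Omega)^3$ and define
\begin{align*}
\cF_0&:=\{f\in L^2(\cO_1)^3\mid(f,\mathbf r)=0\text{ for every rigid motion }\mathbf r\},\\
\cF_1&:=\{f\in L^2(\cO_1)^3\mid(f,\mathbf r)=0\text{ for every rigid motion }\mathbf r\text{ tangent to }\partial\Omega\}.
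\end{align*}
A field on $\cO_1$ with zero symmetric gradient is a rigid motion. Hence $\cF_0$ is the closure of the set of $\dv S$, $S\in C_c^\infty(\cO_1,\Sym)$. We shall prove that
\begin{equation}\label{chain}
\mathcal R_b\supset\mathcal R(\cF_0)\supset\mathcal R(\cF_1)\supset V.
\end{equation}
This implies (iii). Applying \eqref{chain} on $[0,T/2]$ with the target $\widehat y(T/2)$, and then Proposition~\ref{local}, we also obtain (i).

\medskip\noindent\emph{Step 1: $\mathcal R_b\supset\mathcal R(\cF_0)$.}
By (F1), it suffices to treat a strong solution $\overline y$ with force $\overline f=-\dv S$, where $S\in C_c^\infty((0,T)\times\cO_1,\Sym)$. The tensor $\sum_m\chi_m(x)S(t,\ell m)$ converges uniformly to $S$ as $n\to\infty$. It has the form $\sum_lc_l(t)S_l$, with $c_l$ bounded in every $C^k$ and supported in a fixed compact subset of $(0,T)$. Apply Lemma~\ref{select} with $\delta=1$, and then Lemma~\ref{aver} with $f=0$ and $N=\kappa$. Since $\cA\leqslant\kappa^{1/200+o(1)}$, we have $\epsilon\to0$. Hence $\overline y(T)\in\mathcal R_b$.

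\medskip\noindent\emph{Step 2: $\mathcal R(\cF_0)\supset\mathcal R(\cF_1)$.}
We obtain the missing force and torque from the pressure of an oscillating flow on the wall. This mechanism is used in \cite[Section 8]{HLZ} and \cite[Section 12]{LLWZ}; see also \cite[Section 3.1]{HLZZ}.

Let $Z=\dv S$ with $S\in C_c^\infty(\cO_1,\Sym)$. The field $PZ$ is smooth on $\overline\Omega$ and tangent to $\partial\Omega$. The field $\mathcal Q(Z):=(\curl Z)\times PZ$ belongs to $C_c^\infty(\cO_1)^3$, and $\cN(PZ,PZ)=P\mathcal Q(Z)$. If $\mathbf n$ is the outward normal and $\mathbf r$ is a rigid motion, an integration by parts gives
$$(\mathcal Q(Z),\mathbf r)=-\frac12\int_{\partial\Omega}|PZ|^2\,\mathbf r\cdot\mathbf n.$$
In particular $\mathcal Q(Z)\in\cF_1$. We claim that the convex cone generated by the $\mathcal Q(Z)$ in the finite-dimensional space $\cF_1/\cF_0$ is the whole space.

If not, there is a rigid motion $\mathbf r$, not tangent to $\partial\Omega$, such that
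\begin{equation}\label{sign}
\int_{\partial\Omega}|PZ|^2\,\mathbf r\cdot\mathbf n\geqslant0\quad\text{for all }Z.
\end{equation}
Since $\int_{\partial\Omega}\mathbf r\cdot\mathbf n=0$, the open set $\{\mathbf r\cdot\mathbf n<0\}\subset\partial\Omega$ is nonempty. Choose a smooth function $\psi$ supported in it, with nonzero tangential gradient $\nabla_{\partial\Omega}\psi$ and with $\int_{\partial\Omega}\psi\mathbf n=0$. To contradict \eqref{sign}, it suffices to show that $\nabla_{\partial\Omega}\psi$ is a limit in $L^2(\partial\Omega)^3$ of traces of fields $PZ$.

Let $\mathbf g\in L^2(\partial\Omega)^3$ be orthogonal to these traces. By the regularity of the Neumann problem, there is $u\in L^2(\Omega)$ such that
$$(u,\Delta\varphi)=\int_{\partial\Omega}\mathbf g\cdot\nabla\varphi\qquad\text{for all }\varphi\in H^2(\Omega)\text{ with }\partial_{\mathbf n}\varphi=0.$$
The function $u$ is harmonic. Taking $\nabla\varphi=Z-PZ$, we get $(u,\dv\dv S)=0$ for all $S$. So $u$ is affine in $\cO_1$, hence in $\Omega$. Taking now $\varphi$ with trace $\psi$, we get
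$$\int_{\partial\Omega}\mathbf g\cdot\nabla_{\partial\Omega}\psi=-\nabla u\cdot\int_{\partial\Omega}\psi\mathbf n=0.$$
This proves the claim.

Consequently there are finitely many $Z_j$ such that the $\mathcal Q(Z_j)$ span $\cF_1/\cF_0$ and $\sum_j\mathcal Q(Z_j)\in\cF_0$. Let $\overline y$ be a strong solution with force $\overline f\in L^2((0,T),\cF_1)$. By (F1), we may assume that $\overline f\in C_c^\infty((0,T),\cF_1)$. Write $-\overline f=\sum_j\beta_j(t)\mathcal Q(Z_j)$ modulo $\cF_0$, with $\beta_j\in C_c^\infty(0,T)$. Put $a_j:=\zeta_1(\beta_*+\beta_j)^{1/2}$, where $\beta_*$ is a large constant and $\zeta_1\in C_c^\infty(0,T)$ equals $1$ on the supports of the $\beta_j$. Then
$$f:=\overline f+\sum_ja_j^2\mathcal Q(Z_j)$$
takes its values in $\cF_0$.

We use Lemma~\ref{aver} with $B_j=PZ_j$, $N_j=jN$ and $N\to\infty$. The force $g$ is the projection of a force with values in $\cF_0$. The resolvent estimate $\|\ii N(\ii N+A)^{-1}u\|_{L^4}\leqslant C\|u\|_{L^4}$, valid for $u\in H\cap L^4$ by \cite{Gi}, shows that $\cA$ is bounded. As $W_j\to PZ_j$ in $L^2$, the convergence also holds in $L^{15/4}$. By \eqref{basic}, $\epsilon\to0$. Hence $\overline y(T)\in\mathcal R(\cF_0)$.

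\medskip\noindent\emph{Step 3: $\mathcal R(\cF_1)\supset V$.}
Place the origin at the barycenter of $\Omega$. The rigid motions tangent to $\partial\Omega$ generate isometries of $\Omega$, which fix the origin. They form a Lie subalgebra of $\mathfrak{so}(3)$, of dimension $0$, $1$ or $3$. In the first two cases they are all of the form $x\mapsto\lambda e'\times x$, for one unit vector $e'$. The forces $ve'$ then take their values in $\cF_1$, and Proposition~\ref{known} applies.

In the third case $\Omega$ is invariant under $O(3)$, and $\cF_1$ is defined by $\int x\times f=0$. We first show that only the \emph{total torque} $\int_0^T\!\int x\times f$ matters. Fix $\vartheta\in C_c^\infty(\cO_1)$ with integral one. For $J\in\R^3$, the field $w_J:=\frac12\curl(\vartheta J)$ satisfies $\int x\times w_J=J$. Let $y$ be a strong solution with a force $f\in L^2((0,T)\times\cO_1)^3$ of total torque zero. Put $J(t):=\int_0^t\!\int x\times f$ and $w:=w_{J(t)}$. Then $y-w$ has the same initial and final states as $y$. It is a strong solution with the force
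$$f-w_{J'(t)}+\dv\big(\nabla w+\nabla w^T+w\otimes w-y\otimes w-w\otimes y\big),$$
which takes its values in $\cF_1$.

Next, call \emph{loop} a strong solution going from $0$ to $0$ with a force supported in $\cO_1$. We show that loops of any given duration can have any total torque. Let $(f_1,f_2,f_3)$ be an orthonormal basis with $x_0\in\R f_3$, and let $J\in\R f_k$. Go from $0$ to $w_J$ along $\beta(t)w_J$, where $\beta$ increases from $0$ to $1$; the force has total torque $J$. Return to $0$ by Proposition~\ref{known} with $e'=f_k$; the total torque $J_1$ of this second force is orthogonal to $f_k$. In our basis, let
$$O_1:=\mathrm{diag}(-1,1,1),\qquad O_2:=\mathrm{diag}(1,-1,1),\qquad O_3:=\mathrm{diag}(-1,-1,1).$$
The isometry $O_k$ preserves $\Omega$ and $\cO_1$. The image of our loop under $O_k$ is a loop with total torque
$$(\det O_k)O_k(J+J_1)=J-J_1.$$
The two loops together have total torque $2J$. Six loops therefore give any vector.

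Finally, let $y^1\in V$. By Proposition~\ref{known}, go from $y^0$ to $0$ on $[0,T/3]$, and from $0$ to an arbitrarily small neighborhood of $y^1$ on $[2T/3,T]$. On $[T/3,2T/3]$, insert loops which cancel the total torque of these two controls. We get $y^1\in\mathcal R(\cF_1)$. This proves \eqref{chain}, and with it Theorem~\ref{main}.
\cqfd

\appendix
\section{Appendix: Proof of Lemma~\ref{CI}}\label{app}
This is one step of a convex integration scheme \cite{DS} with concentrated waves \cite{MS,Luo}, adapted to fields of the form $\Pi\varphi$. Below, $\Gamma^C$ denotes a power of $\Gamma$ whose exponent does not depend on the parameters $\mu,\sigma\geqslant1$.

Let $R_*$ be a mollification of $R$ at the scale $\Gamma^{-3}$, so that $|R-R_*|\leqslant C\Gamma^{-2}$. Let $\chi_\Gamma\in C_c^\infty(\cO_{r+1/\Gamma})$ take values in $[0,1]$, equal $1$ on the support of $R_*$, and satisfy $\|\chi_\Gamma\|_{C^4}\leqslant\Gamma^C$. Put
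$$\varrho:=C_0(\Gamma^{-2}+|R_*|^2)^{1/2},\qquad a_\nu:=\chi_\Gamma\,\gamma_\nu(\varrho I+R_*)^{1/2}.$$
By \eqref{geom},
\begin{equation}\label{amp}
\sum_\nu a_\nu^2\,\eta_\nu\otimes\eta_\nu=\chi_\Gamma^2\varrho I+R_*,\qquad\|a_\nu\|_{C^4}\leqslant\Gamma^C,\qquad\|a_\nu\|^2\leqslant C(\|R\|_{L^1}+1/\Gamma).
\end{equation}

Fix $g_0\in C_c^\infty(0,1)$ with $\int g_0=0$ and $\int g_0^2=1$. Let $g$ be the $1$-periodic function equal to $\mu^{1/2}g_0(\mu t)$ on $[0,1]$. Let $G$ and $\Theta$ be the periodic functions of mean zero such that $G''=g$ and $\Theta''=g^2-1$. They are bounded in $C^1$ uniformly in $\mu$. Set $g_\nu(x):=g(\sigma\xi_\nu\cdot x)$ and
$$\psi:=\sigma^{-2}\sum_\nu a_\nu G(\sigma\xi_\nu\cdot x),\qquad\varphi':=\varphi+\psi,\qquad w:=\Pi\psi,\qquad U:=\Pi\varphi.$$
Up to uniform errors of size $\Gamma^C/\sigma$, we have
$$\nabla\psi=0,\qquad\Delta\psi=\sum_\nu a_\nu g_\nu,\qquad w=\sum_\nu a_\nu g_\nu\eta_\nu.$$
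An integration by parts gives $\|a_\nu g_\nu\|^2=\|a_\nu\|^2+O(\Gamma^C/\sigma)$. Since the $\xi_\nu$ are pairwise non-parallel, Fubini's theorem gives
\begin{equation}\label{thin}
\|g_\nu\|_{L^{15/8}(\cO_3)}\leqslant C\mu^{-1/30},\qquad\|g_\nu g_{\nu'}\|_{L^{15/8}(\cO_3)}\leqslant C\mu^{-1/15}\quad(\nu\neq\nu').
\end{equation}

It remains to remove the oscillating part of the self-interactions. For each $\nu$, write $\xi=\xi_\nu$, $\eta=\eta_\nu$, $\partial_\xi=\xi\cdot\nabla$, $\partial_\eta=\eta\cdot\nabla$ and $u:=\sigma^{-2}a_\nu^2\Theta(\sigma\xi\cdot x)$. The symmetric tensor
$$T_\nu:=\partial_\xi^2u\;\eta\otimes\eta-\partial_\xi\partial_\eta u\;(\xi\otimes\eta+\eta\otimes\xi)+\partial_\eta^2u\;\xi\otimes\xi$$
is divergence-free. Since $\xi\cdot\eta=0$, it equals $a_\nu^2(g_\nu^2-1)\eta\otimes\eta+O(\Gamma^C/\sigma)$. Define $R'$ by
$$(U+w)\otimes(U+w)+R'=U\otimes U+R+\chi_\Gamma^2\varrho I+\sum_\nu T_\nu.$$
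Then $(\varphi',R')$ is a subsolution in $\cO_{r+1/\Gamma}$. By \eqref{amp},
$$R'=R-R_*-U\otimes w-w\otimes U-\sum_{\nu\neq\nu'}a_\nu a_{\nu'}g_\nu g_{\nu'}\,\eta_\nu\otimes\eta_{\nu'}+O(\Gamma^C\mu^{1/2}/\sigma),$$
so that, by \eqref{thin},
$$\|R'\|_{L^{15/8}}\leqslant C\Gamma^{-2}+\Gamma^C(\mu^{-1/30}+\mu^{1/2}/\sigma).$$
Choose for $\mu$ a large fixed power of $\Gamma$, and then for $\sigma$ a larger one. This gives the estimates on $R'$ in $L^{15/8}$, on $\nabla\psi$ and on $\Delta\psi$. The norms $\|U+w\|_{C^2}$ and $\|R'\|_{C^1}$ are bounded by polynomials in $\Gamma$, $\mu$ and $\sigma$, which determines $q$.
\cqfd

\end{document}
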